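\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Rational and nodal curves on general blow-ups of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the divisor classes which contain an irreducible rational curve on the blow-up of the projective plane at any number of very general points, and hence the non-zero genus zero Gromov-Witten invariants of these surfaces. Each of these classes contains irreducible nodal curves of every genus between zero and the arithmetic genus. This solves the existence problem for nodal curves in all classes of positive anticanonical degree; a complete answer was known for at most nine points, by work of G.-M.~Greuel, C.~Lossen and E.~Shustin. The curves are deformations of trees which wind around a nodal cubic.
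\end{abstract}

\maketitle

\section{Introduction}

In this paper, we decide for which integers $d,m_1,\ldots,m_r$ there is an irreducible rational curve of degree $d$ in the complex projective plane with multiplicity $m_i$ at the $i$-th of $r$ general points. There are two known constraints. The first is the inequality $\sum_i m_i<3d$. The second is that the curve has to remain a curve on the blown-up plane after every Cremona transformation centred at the points.\\[1ex]
Our main result, Theorem \ref{rational} below, states that there is no further constraint, apart from the obvious one excluding several lines through a point. Moreover, the curve can be chosen with nodal strict transform. It then deforms to nodal curves of every genus up to the arithmetic genus, see Theorem \ref{nodal}.\\[1ex]
For $r=0$, the existence of nodal curves of every possible genus is a theorem of F.~Severi \cite{Se}. G.-M.~Greuel, C.~Lossen and E.~Shustin \cite{GLS} studied the same problem on general blow-ups of the plane. They solved it for $r\leq 9$ and gave a sufficient condition for $r\geq 10$. Much more is known at the opposite end, where the curve on the blow-up is smooth; see B.~Harbourne \cite{Ha} for points on a cubic and T.~Mignon \cite{Mi} for bounded multiplicities. On the enumerative side, L.~G\"ottsche and R.~Pandharipande \cite{GP} proved that the inequality above is necessary (see also \cite{dF}), and found a recursion for the number of rational curves. This recursion has terms of both signs, so it does not show when the number is non-zero. The main difficulty for $r\geq 10$ lies in the classes with $\sum_i m_i=3d-1$ and large multiplicities: their rational curves are rigid, and no reducible union of rational curves is available for smoothing.\\[1ex]
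We specialize the points to a nodal cubic, and map a tree of rational curves onto the union of the cubic and some exceptional curves. Maps of this kind have a history. J.~Bryan and N.~C.~Leung \cite{BL} used chains covering a nodal fibre to count curves on elliptic surfaces, and for $r=9$ our maps are among theirs. Deformations of rigid unramified trees are used in \cite{BHT} to construct rational curves on K3 surfaces, and X.~Chen \cite{Ch} proves nodality of rational curves on K3 surfaces by analysing their non-reduced limits. The present setting needs two further ingredients. The cubic is a negative curve, and we compensate for this by distributing exceptional curves evenly over the sheets of the cover. We then compute the first order deformation of every sheet, and arrange that the sheets leave the cubic at very different speeds. Rouch\'e's theorem locates their intersections, which turn out to be nodes.\\[1ex]
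As further applications, we treat classes with arbitrarily many additional simple points, and we obtain a combinatorial lower bound for the Gromov-Witten invariants.\\[1ex]
The remainder of this section fixes the notation and states the results. Section \ref{methods} contains the deformation theory which we need, including a criterion for a deformation of a multiple cover to be nodal. In Section \ref{chains}, we construct the covers and verify the criterion. The main results are deduced in Section \ref{app}, and Section \ref{comb} is devoted to counting the covers and their nodes.

\subsection{Blow-ups of the plane}\label{blowups}

Let $X$ be the blow-up of $\PP^2$ at distinct points $p_1,\ldots,p_r$. We assume $r\geq 3$, which is no restriction since multiplicity zero is allowed. Denote by $H$ the class of a line, by $E_i$ the exceptional curves and by $K=-3H+\sum_iE_i$ the canonical class. For
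$$\beta=(d;m_1,\ldots,m_r)=dH-\sum_im_iE_i,$$
the anticanonical degree and the arithmetic genus are
$$-K\cdot\beta=3d-\sum_im_i,\qquad p_a(\beta)=\frac{(d-1)(d-2)}{2}-\sum_i\frac{m_i(m_i-1)}{2}.$$
We call $\beta$ standard if
$$d>0,\qquad m_1\geq\ldots\geq m_r\geq 0,\qquad d\geq m_1+m_2+m_3.$$
Cremona equivalence of classes is generated by the permutations of the $m_i$ and by
$$(d;m_1,\ldots,m_r)\mapsto(d+e;m_1+e,m_2+e,m_3+e,m_4,\ldots,m_r),$$
where $e=d-m_1-m_2-m_3$. This substitution is the change of basis in ${\rm Pic}(X)$ induced by the quadratic transformation centred at $p_1,p_2,p_3$.\\[1ex]
A statement holds for general (resp.~very general) points if it holds outside a proper closed subset (resp.~a countable union of proper closed subsets) of $(\PP^2)^r$. A quadratic transformation takes very general points to very general points, see \cite{Na}. For such points, nefness of a class and the existence of irreducible or nodal curves of given genus in it are therefore invariant under Cremona equivalence.

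\subsection{Severi varieties and Gromov-Witten invariants}\label{gw}

A curve is called nodal if it is reduced and all its singularities, if any, are nodes. The Severi variety $V(\beta,g)$ parametrizes the irreducible nodal curves on $X$ of class $\beta$ and geometric genus $g$.\\[1ex]
Put $n_\beta=-K\cdot\beta-1$. If $n_\beta\geq 0$, we denote by $N_\beta$ the genus zero Gromov-Witten invariant of $X$ in class $\beta$ with $n_\beta$ point insertions; otherwise we put $N_\beta=0$. For $\beta\neq 0$ and general $p_i$, the following facts are proved in \cite[Section 4]{GP}:
\begin{itemize}
\item If $n_\beta<0$, there is no stable map of genus zero to $X$ of class $\beta$.
\item If $n_\beta\geq 0$, only finitely many such maps pass through $n_\beta$ general points of $X$. Each has source $\PP^1$ and is birational onto its image, and $N_\beta$ counts them with positive multiplicities.
\end{itemize}

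\subsection{Main results}\label{results}

We first state the existence theorem for standard classes, in terms of plane curves.

\begin{thm}\label{nodal}
Let $\beta=(d;m_1,\ldots,m_r)$ be a standard class with $m_1<d$ and $\sum_im_i<3d$, and let $p_1,\ldots,p_r$ be general. Then $p_a(\beta)\geq 0$, and for every $0\leq g\leq p_a(\beta)$ there is an irreducible plane curve of degree $d$ and geometric genus $g$ which has an ordinary point of multiplicity $m_i$ at $p_i$ for all $i$, and only nodes elsewhere. In particular, $V(\beta,g)\neq\emptyset$.
\end{thm}

The case $g=0$ leads to the classification of the classes of rational curves:

\begin{thm}\label{rational}
Let $X$ be the blow-up of $\PP^2$ at very general points. For a class $\beta\neq 0$, the following are equivalent:
\begin{enumerate}
\item $\beta$ is the class of an irreducible rational curve,
\item $\beta$ is the class of an irreducible nodal rational curve,
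\item $N_\beta>0$,
\item $\beta$ is Cremona equivalent to $E_r$, to $H-E_1$, or to a standard class with $m_1<d$ and $\sum_im_i<3d$,
\item $\beta$ is the class of a $(-1)$-curve, or is nef with $\beta^2=0$ and $K\cdot\beta=-2$, or is nef with $\beta^2>0$ and $K\cdot\beta<0$.
\end{enumerate}
If $K\cdot\beta<0$, then $V(\beta,g)\neq\emptyset$ if and only if these conditions hold and $0\leq g\leq p_a(\beta)$.
\end{thm}

For equal multiplicities, the answer is a single inequality:

\begin{cor}\label{homogeneous}
Let $r\geq 9$ and $m\geq 1$. An irreducible rational plane curve of degree $d$ with multiplicity $m$ at $r$ general points exists if and only if $3d>rm$.
\end{cor}

The simple points can be left out of the hypothesis of Theorem \ref{nodal}, which gives a complete answer also for many classes with $K\cdot\beta\geq 0$:

\begin{cor}\label{simple}
Let $\beta$ be a standard class with $m_1<d$ and $\sum_{m_i\geq 2}m_i<3d$. For general points, $V(\beta,g)\neq\emptyset$ if and only if
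$$\max(0,1+K\cdot\beta)\leq g\leq p_a(\beta).$$
\end{cor}

\begin{rem}
Two related questions are not settled here. We do not prove that all rational curves on a very general $X$ are nodal. Neither do we treat curves of positive genus with $K\cdot\beta\geq 0$ beyond Corollary \ref{simple}; for $K\cdot\beta>0$, already the existence of smooth curves is part of Hirschowitz's conjecture \cite{Hi}.
\end{rem}

\section{Deformation methods}\label{methods}

The first two parts of this section recall standard facts. The third contains the criterion by which we will recognize nodal curves.

\subsection{Unramified maps}\label{unramified}

Let $T$ be a projective nodal curve and $f:T\to Y$ an unramified map to a smooth projective surface. Thus $f$ is a local embedding in the analytic topology, although it may cover components of its image several times. Its normal sheaf is the line bundle
$$N_f=\omega_T\otimes f^*\omega_Y^{-1}.$$
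The first order deformations of $f$, with $T$ allowed to vary, are given by $H^0(T,N_f)$, and the obstructions lie in $H^1(T,N_f)$; see \cite[Section 2]{GHS} and \cite[Section 4]{BHT}. In particular, suppose that $T$ is connected, that both groups vanish, and that $Y$ is a fibre of a smooth projective family over a base $B$. Then the relative moduli space of stable maps is \'etale over $B$ at $f$, so that $f$ deforms uniquely to all nearby fibres.

\subsection{Smoothing of nodes}\label{smoothing}

Let $C\subset X$ be a nodal curve all of whose components $C_i$ satisfy $K\cdot C_i<0$. The normal bundle of the normalization of $C_i$ has degree greater than $2g(C_i)-2$, so its first cohomology vanishes. Consequently, any subset of the nodes of $C$ can be smoothed by an arbitrarily small deformation of $C$ in its linear system which preserves the other nodes. Moreover, if $K\cdot\beta<0$, then $V(\beta,g)$ is empty or smooth of pure dimension $-K\cdot\beta+g-1$. This extension of Severi's method is due to A.~Tannenbaum \cite{Ta}; see also \cite{GK}.

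\subsection{A criterion for nodality}\label{criterion}

Let $\DD$ be a small disc with coordinate $t$, let $\cX\to\DD$ be a smooth proper family of surfaces $X_t$, and let $\Delta\subset X_0$ be a nodal curve. Let $\cT\to\DD$ be a flat proper family of possibly disconnected nodal curves $T_t$. We consider a map $\varphi:\cT\to\cX$ over $\DD$ such that $\varphi_0:T_0\to X_0$ is unramified with image contained in $\Delta$.\\[1ex]
For $P\in\Delta$, we call coordinates $(x,y,t)$ on $\cX$ centred at $P$ adapted if $\Delta$ is given in $X_0$ by $y=0$ or by $xy=0$. The map $\varphi$ embeds a neighbourhood of each point of $\varphi_0^{-1}(P)$ in $\cX$. We call the images, one for each such point, the germs of $\varphi$ at $P$. Being flat over $\DD$, each germ is a hypersurface of one of the types
$${\rm (a)}\;\; y=t\,h(x,t),\qquad{\rm (b)}\;\; x=t\,h(y,t),\qquad{\rm (c)}\;\; xy=t\,h(x,y,t),$$
with $h$ holomorphic. Type (c) occurs precisely for the nodes of $T_0$, and only type (a) occurs if $P$ is a smooth point of $\Delta$. We call $h(0)$ the speed of the germ.

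\begin{lem}\label{crit}
Suppose that at every $P\in\Delta$, the following holds in some adapted coordinates.
\begin{enumerate}
\item If $P$ is a smooth point of $\Delta$, no three germs have the same speed, and two germs of the same speed have different values $\partial_xh(0)$.
\item If $P$ is a node of $\Delta$, germs of the same type have different speeds, and germs of type {\rm (c)} have non-zero speed.
\end{enumerate}
Then, for small $t\neq 0$, the curve $T_t$ is smooth and $\varphi_t$ is the normalization of a nodal curve in $X_t$.
\end{lem}

Since the germs of type (c) have non-zero speed, all germs have smooth fibres for $t\neq 0$. Thus $T_t$ is smooth and $\varphi_t$ is an immersion. By compactness, it remains to show that in a small neighbourhood of each $P$ in $\cX$, and for $t\neq 0$, the fibres of the germs meet transversally and at most two at a time.\\[1ex]
Two germs of the same type and of different speeds are disjoint near $P$ for $t\neq 0$. In case (1), two germs of the same speed are graphs whose slopes $t\,\partial_xh$ differ near $P$. This settles case (1).\\[1ex]
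In case (2), a common point of $y=th$ and $xy=th'$ with $t\neq 0$ satisfies $xh=h'$. This is impossible near $P$, because $h'(0)\neq 0$. The same argument applies to type (b), so a germ of type (c) meets no other germ. The only remaining intersections are between one germ of type (a) and one of type (b). They are transversal, since the two tangent directions are close to the two axes. This proves the lemma.

\section{Techniques for covers of a nodal cubic}\label{chains}

\subsection{Setup on the cubic}\label{setup}

For $\ep\in\CC^*$, consider the plane cubic defined by
$$F=\xi_0\xi_1\xi_2-\ep\xi_0^3-\xi_1^3.$$
It has a node at $o=[0:0:1]$, and its normalization is
$$z\mapsto[z:z^2:\ep+z^3],$$
with $z=0$ and $z=\infty$ corresponding to the two branches at $o$. The parameters of three collinear smooth points have product $-\ep$. On the open set $\xi_0\xi_1\neq 0$, we use the coordinates $(z,w)\in\CC^*\times\CC$ given by
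$$(\xi_0,\xi_1,\xi_2)=(z,\,z^2,\,\ep+z^3+wz^{-3}).$$
For this representative we have $F=w$.\\[1ex]
Choose distinct $z_1,\ldots,z_r\in\CC^*$, and let $X_0$ be the blow-up of the plane at the points $p_i=(z_i,0)$. Let $D\subset X_0$ be the strict transform of the cubic; its class is $-K$. For $a<b$, let $L_{ab}$ be the strict transform of the line through $p_a$ and $p_b$. We put
$$\cE=\{E_i\mid 1\leq i\leq r\}\cup\{L_{ab}\mid 1\leq a<b\leq r\},\qquad\Delta=D\cup\bigcup_{\Gamma\in\cE}\Gamma.$$
If no three of the $p_i$ are collinear, each $\Gamma\in\cE$ is a $(-1)$-curve. It meets $D$ transversally in one point, with parameter
$$z_\Gamma=z_i\mbox{ for }\Gamma=E_i,\qquad z_\Gamma=z_{ab}:=-\frac{\ep}{z_az_b}\mbox{ for }\Gamma=L_{ab}.$$
For general $(z_1,\ldots,z_r,\ep)$, the numbers $z_i$ and $z_{ab}$ are pairwise different. In particular, no three of the $p_i$ are collinear, and curves $L_{ab}$ with a common index are disjoint. Furthermore, no three of the $L_{ab}$ have a common point, as one sees by moving one of the six points involved along the cubic. Hence $\Delta$ is a nodal curve.\\[1ex]
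We fix $z_1,\ldots,z_r$ such that these properties hold for all but finitely many $\ep$. From now on, $\ep$ is a small positive real number.

\subsection{Chains}\label{defchains}

\begin{defi}
A chain is a sequence $S=(S_1,\ldots,S_k)$ of subsets of $\cE$, where $k\geq 1$, such that $|S_1|=r-8$ and $|S_j|=r-9$ for $j\geq 2$. Its class is
$$\beta(S)=-kK+\sum_{j=1}^k\sum_{\Gamma\in S_j}\Gamma.$$
\end{defi}

Since $K^2=9-r$, we have $-K\cdot\beta(S)=1$.\\[1ex]
With a chain $S$, we associate a nodal curve $T_S$ of arithmetic genus zero. Take $k$ copies $D_1,\ldots,D_k$ of the normalization of $D$, called the sheets, and glue $\infty\in D_j$ to $0\in D_{j+1}$ for $j<k$. For each $\Gamma\in S_j$, attach a copy of $\Gamma$ to $D_j$ by identifying its point $\Gamma\cap D$ with $z_\Gamma\in D_j$. These copies are called the leaves. The natural map $f_S:T_S\to X_0$ has class $\beta(S)$. It is unramified, because the two branches at any node of $T_S$ are mapped to the two branches at a node of $\Delta$.

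\begin{lem}\label{rigid}
The normal bundle of $f_S$ has no cohomology.
\end{lem}

On a component $C$ containing $v$ nodes of $T_S$, the normal bundle has degree $-K\cdot C-2+v$. This is zero for a leaf. The sheet $D_j$ carries $r-9+\delta_{j1}$ leaves and meets $2-\delta_{j1}-\delta_{jk}$ other sheets, so the degree on $D_j$ is $-\delta_{jk}$. A global section therefore vanishes on $D_k$, and then on one component after the other. The total degree is $-1$, so the Euler characteristic is zero, and the lemma follows.\\[1ex]
By Section \ref{unramified}, the map $f_S$ deforms uniquely when the points $p_i$ are moved in the plane. The rest of this section is devoted to the proof of the following statement.

\begin{pro}\label{chainnodal}
Let $S$ be a chain such that $E_1\notin S_j$ for all $j$. Then, on the blow-up at $r$ general points, there is an irreducible rational curve $C$ of class $\beta(S)$ such that $C\cup E_1\cup\ldots\cup E_r$ is nodal.
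\end{pro}

\subsection{The first order deformation}\label{first}

We fix a chain as in the proposition. We move $p_1$ off the cubic by putting $p_1(t)=(z_1,t)$, and keep the other points fixed. Let $\cX\to\DD$ be the resulting family of blow-ups, and let $\varphi:\cT\to\cX$ be the deformation of $f_S$. Every $\Gamma\in\cE$ extends to a family of $(-1)$-curves, which is a smooth divisor $\widehat\Gamma\subset\cX$.\\[1ex]
Near a point of $D_j$ different from $0$, $\infty$ and the $z_\Gamma$, the functions $z$ and $t$ are coordinates on $\cT$, and $\varphi$ is given by
\begin{equation}\label{sheet}
w=t\,s_j(z)+O(t^2)
\end{equation}
for a holomorphic function $s_j$. We determine $s_j$ from its behaviour at the excluded points.\\[1ex]
At the point $D\cap\Gamma$, we choose adapted coordinates $x,y$ and define a function $s_j^\Gamma$ as follows:
$$\begin{array}{l|l|l|l}
\Gamma&x&y&s_j^\Gamma\\ \hline\hline
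E_1&z-z_1&(w-t)/(z-z_1)&s_j-1\\ \hline
E_i,\; i\geq 2&z-z_i&w/(z-z_i)&s_j\\ \hline
L_{ab}&\mbox{a local equation of }\widehat\Gamma&w&(z-z_{ab})s_j
\end{array}$$
In each case $x$ is a local equation of $\widehat\Gamma$, and (\ref{sheet}) gives
$$xy=t\,\lambda_\Gamma(z)s_j^\Gamma(z)+O(t^2),$$
where $\lambda_\Gamma$ is holomorphic and non-zero at $z_\Gamma$ and does not depend on $j$. We compare this with the equation of the germ of $\varphi$ through $z_\Gamma\in D_j$, and find:
\begin{equation}\label{atgamma}
\begin{array}{ll}
\lambda_\Gamma s_j^\Gamma=h(x,0,0)&\mbox{if }\Gamma\in S_j,\mbox{ the germ being of type (c),}\\[0.5ex]
\lambda_\Gamma s_j^\Gamma=x\,h(x,0)&\mbox{if }\Gamma\notin S_j,\mbox{ the germ being of type (a).}
\end{array}
\end{equation}
Thus $s_j^\Gamma$ is holomorphic at $z_\Gamma$, and it vanishes there if $\Gamma\notin S_j$. In particular, $s_j(z_1)=1$ for all $j$.\\[1ex]
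At the node $o$, we choose coordinates on the plane with $xy=F/\xi_2^3$. Then (\ref{sheet}) gives
$$xy=t\,\frac{s_j(z)}{(\ep+z^3)^3}+O(t^2).$$
As before, the coefficient of $t$ is holomorphic at $0$ and at $\infty$. It vanishes at $0\in D_1$ and at $\infty\in D_k$, which are smooth points of $T_S$. At $\infty\in D_j$ and at $0\in D_{j+1}$, it equals the speed of the germ of type (c) joining these two sheets. Hence
\begin{equation}\label{atnode}
s_1(0)=0,\qquad\lim_{z\to\infty}\frac{s_j(z)}{z^9}=\frac{s_{j+1}(0)}{\ep^3}\;\mbox{ for }j<k,\qquad\lim_{z\to\infty}\frac{s_k(z)}{z^9}=0.
\end{equation}

These conditions can be solved explicitly. Let $a_j$ be the number of curves $L_{ab}$ in $S_j$, and put $I_j=\{i\geq 2\mid E_i\notin S_j\}$, so that $|I_j|=8+a_j-\delta_{j1}$. Define
$$u_j(z)=\gamma_j\,z^{\delta_{j1}}\prod_{i\in I_j}(z-z_i)\prod_{L_{ab}\in S_j}(z-z_{ab})^{-1},$$
where the constant $\gamma_j$ is determined by $u_j(z_1)=1$. Then $u_j(z)/z^8$ tends to $\gamma_j$ at infinity. By (\ref{atgamma}) and (\ref{atnode}), the quotient $s_j/u_j$ is an entire function of at most linear growth, with value $1$ at $z_1$. We have proved:

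\begin{lem}\label{formula}
We have $s_j(z)=u_j(z)\bigl(1+c_j(z-z_1)\bigr)$, where the constants $c_j$ are given recursively by $c_k=0$ and
$$\ep^3\gamma_jc_j=u_{j+1}(0)\,(1-c_{j+1}z_1)\quad\mbox{for }j<k.$$
\end{lem}

\subsection{Separation of the sheets}\label{separation}

Fix a small $\rho>0$, independent of $\ep$, and consider the discs
$$U_{E_i}=\{|z-z_i|<\rho\},\qquad U_{L_{ab}}=\{|z-z_{ab}|<\rho\ep\},\qquad U_0=\{|z|<\rho\ep\}.$$
We choose $\rho$ such that their closures are pairwise disjoint for all small $\ep$. Let $\Omega\subset\CC$ be the complement of their union.

\begin{lem}\label{zeros}
For small $\ep$, the following holds.
\begin{enumerate}
\item We have $s_j^\Gamma(z_\Gamma)\neq 0$ if $\Gamma\in S_j$, and $s_j(0)\neq 0$ if $j\geq 2$.
\item For $j<l$, the function $s_j-s_l$ has no zero in $\Omega$.
\item For $j<l$, the function $s_j^\Gamma-s_l^\Gamma$ has no zero in $U_\Gamma$ if $\Gamma\in S_j$. Otherwise it has exactly one zero there, which is simple.
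\item For $j<l$, the function $s_j-s_l$ has no zero in $U_0$ if $j\geq 2$. For $j=1$ it has exactly one zero there, which is simple.
\end{enumerate}
\end{lem}

We write $A\asymp B$ if $|A/B|$ lies between two positive constants which depend neither on the small parameter $\ep$ nor on $z\in\Omega$. Since $z_{ab}\asymp\ep$, we have $\gamma_j\asymp 1$, and $u_j(0)\asymp\ep^{-a_j}$ for $j\geq 2$. Put
$$M_j=\prod_{l>j}\ep^{-3-a_l},$$
so that $M_k=1$. By descending induction, Lemma \ref{formula} gives $c_j\asymp M_j$ for $j<k$. In particular, for $j<k$ the zero $z_1-1/c_j$ of the factor $1+c_j(z-z_1)$ tends to $z_1$ as $\ep\to 0$, while for $j=k$ this factor is constant. Together with the formula for $u_j$, this proves (1).\\[1ex]
On $\Omega$ we have
$$z-z_i\asymp 1+|z|,\qquad z-z_{ab}\asymp z,$$
and $1+c_j(z-z_1)\asymp M_j(1+|z|)$ for $j<k$. The function $\theta=(1+|z|)/|z|$ satisfies $1\leq\theta\leq 1+(\rho\ep)^{-1}$ on $\Omega$. Counting factors, we obtain
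$$s_j\asymp M_j\,(1+|z|)^{9-\delta_{jk}}\,\theta^{a_j-\delta_{j1}}.$$
For $j<l$, we have $M_l/M_j\leq\ep^{3+a_l}$, and therefore
$$|s_l/s_j|=O\bigl(\ep^{3+a_l}\theta^{a_l+1}\bigr)=O(\ep^2)$$
uniformly on $\Omega$. Thus $|s_l|<|s_j|$ on $\Omega$ for small $\ep$, which proves (2).\\[1ex]
The boundaries of the discs belong to $\Omega$, so Rouch\'e's theorem applies. In $U_{E_i}$, the function $s_j^{E_i}-s_l^{E_i}=s_j-s_l$ has as many zeros as $s_j$. There is none if $E_i\in S_j$, and one otherwise: it is $z_i$ for $i\geq 2$, and $z_1-1/c_j$ for $i=1$ (note that $j<k$). In $U_{L_{ab}}$, the function $(z-z_{ab})(s_j-s_l)$ has as many zeros as $(z-z_{ab})s_j$. Again there is none if $L_{ab}\in S_j$, and one otherwise. Finally, $s_j$ has one zero in $U_0$ for $j=1$, and none for $j\geq 2$. This proves (3) and (4).

\subsection{From chains to nodal curves}\label{conclusion}

We now prove Proposition \ref{chainnodal}. Fix $\ep$ as in Lemma \ref{zeros}. We verify the hypotheses of Lemma \ref{crit} for the map
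$$\cT\sqcup\widehat E_1\sqcup\ldots\sqcup\widehat E_r\to\cX$$
given by $\varphi$ and the inclusions. There are four kinds of points $P\in\Delta$.\\[1ex]
{\it Smooth points of $\Delta$ on $D$.} If $P$ has parameter $z_0$, we use $x=z-z_0$ and $y=w$. There is one germ for each sheet, with speed $s_j(z_0)$ and $\partial_xh(0)=s_j'(z_0)$. Suppose that $s_j(z_0)=s_l(z_0)$ with $j<l$. By Lemma \ref{zeros}, the point $z_0$ lies in one of the discs and is a simple zero of $s_j-s_l$. It remains to exclude three equal speeds.

If $z_0\in U_0$, then $j=1$. If $z_0\in U_\Gamma$, then $\Gamma\notin S_j$. In this case also $\Gamma\in S_l$, since otherwise the unique zero of $s_j^\Gamma-s_l^\Gamma$ in $U_\Gamma$ would be $z_\Gamma\neq z_0$. In both cases, an index cannot be the larger one in one coincidence at $z_0$ and the smaller one in another. Hence no three speeds agree.\\[1ex]
{\it The node $o$.} The points $0\in D_1$ and $\infty\in D_k$ lie over different branches of $D$, so they give one germ of type (a) and one of type (b). The germs of type (c) have speeds $\ep^{-3}s_j(0)$ for $2\leq j\leq k$. These are non-zero and pairwise different by Lemma \ref{zeros}(1) and (4).\\[1ex]
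{\it The points $D\cap\Gamma$.} By (\ref{atgamma}), the speeds of the germs of type (c) are, up to a common non-zero factor, the values $s_j^\Gamma(z_\Gamma)$ for $\Gamma\in S_j$. They are non-zero and pairwise different by Lemma \ref{zeros}(1) and (3). Likewise, the speeds of the germs of type (a) are, up to a common non-zero factor, the derivatives of $s_j^\Gamma$ at $z_\Gamma$ for $\Gamma\notin S_j$. The difference of two of these functions vanishes at $z_\Gamma$, and this zero is simple by Lemma \ref{zeros}(3). Thus these speeds are pairwise different as well. There is at most one germ of type (b), namely $\widehat E_i$ if $\Gamma=E_i$.\\[1ex]
{\it Points of $\Gamma\setminus D$.} Let $\sigma$ be a section of $\cO_\cX(\widehat\Gamma)$ with divisor $\widehat\Gamma$. If $\Gamma\in S_j$, the restriction of $t^{-1}\varphi^*\sigma$ to the corresponding leaf is a section $\sigma_j$ of $\cO_\Gamma(\Gamma)\simeq\cO_{\PP^1}(-1)$ which is holomorphic away from $\Gamma\cap D$. At that point, the equation $x=th/y$ shows that $\sigma_j$ has a simple pole. Up to a factor independent of $j$, its leading coefficient is the speed $\kappa_j$ of the germ of type (c) joining the leaf to $D_j$.

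The sections of $\cO_{\PP^1}(-1)$ with at most a simple pole at a given point form a one-dimensional space, and its non-zero elements vanish nowhere. We have just seen that the $\kappa_j$ are non-zero and pairwise different. Hence the $\sigma_j$ take non-zero and pairwise different values at every $P\in\Gamma\setminus D$.

At such a point $P$, we include local equations of the one or two divisors $\widehat\Gamma$ through $P$ among the adapted coordinates. The speeds of the leaves over $\Gamma$ are then the values $\sigma_j(P)$ in a local trivialization, while the additional germ $\widehat E_i$ present for $\Gamma=E_i$ has speed zero. So germs of the same type have different speeds, and there is no germ of type (c).\\[1ex]
By Lemma \ref{crit}, for small $t\neq 0$ the fibre of $\cT$ is smooth, hence isomorphic to $\PP^1$. It is mapped birationally onto a curve $C_t\subset X_t$ of class $\beta(S)$ whose union with the $E_i$ is nodal. The normal bundle of this map is $\cO_{\PP^1}(-1)$. By Section \ref{unramified}, the map deforms to the blow-ups at all nearby configurations of $r$ points, and the union remains nodal. The configurations for which such a curve exists form a constructible subset of $(\PP^2)^r$. Since it contains a non-empty analytically open set, it contains a dense Zariski open set. This proves Proposition \ref{chainnodal}.

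\section{Proofs of the main results and applications}\label{app}

\subsection{Chains in a standard class}

The inequality $d\geq m_1+m_2+m_3$ enters the construction through the following lemma.

\begin{lem}\label{decomposition}
Let $\beta$ be a standard class with $m_3\geq 1$ and $\sum_im_i=3d-1$. Then $\beta=\beta(S)$ for a chain $S$ with $E_1\notin S_j$ for all $j$.
\end{lem}

Put $k=m_3$ and $\ell=d-3k$. Since $\beta$ is standard,
$$\ell\geq(m_1-k)+(m_2-k)\geq 0.$$
Form the weakly increasing sequence $i_1\leq i_2\leq\ldots$ in which $1$ occurs $m_1-k$ times, $2$ occurs $m_2-k$ times, and each $i\geq 3$ occurs $m_i$ times. Its length is $3d-1-2k=3\ell+7k-1$. We can therefore form the $\ell$ pairs
$$(a,b)=(i_s,\,i_{s+\ell+k}),\qquad 1\leq s\leq\ell.$$
The entries $1$ and $2$ occur only in the first $\ell$ places, so $b\geq 3$ in each pair. Thus $b$ occurs at most $k$ times in the sequence. It follows that $a<b$, and that the same pair arises for at most $k$ values of $s$.\\[1ex]
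Let $n_i$ be the number of values of $s$ whose pair contains $i$. The $2\ell$ places used are different and include the first $\ell$ places. Hence $n_1=m_1-k$, $n_2=m_2-k$, and $n_i\leq m_i\leq k$ for $i\geq 3$. The numbers $e_i=k-m_i+n_i$ therefore satisfy $e_1=e_2=0$ and $0\leq e_i\leq k$, and we have
$$\beta=-kK+\sum_{s=1}^{\ell}L_{i_s\,i_{s+\ell+k}}+\sum_{i=3}^re_iE_i.$$
This writes $\beta+kK$ as a sum of curves from $\cE\setminus\{E_1\}$, each of which occurs at most $k$ times. Intersecting with $-K$, we see that there are $k(r-9)+1$ summands. In particular, either $r\geq 9$, or $r=8$ and $k=1$.\\[1ex]
List the summands so that equal ones are consecutive, and put the $n$-th of them into $S_j$, where $1\leq j\leq k$ and $j\equiv n\bmod k$. No curve is put twice into the same set. The set $S_1$ receives $r-8$ curves and each of the others receives $r-9$, as required.

\subsection{Nodal curves of every genus}

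We prove Theorem \ref{nodal}. Points of multiplicity zero can be chosen off the curve at the end, so we ignore them. We first construct an irreducible nodal rational curve $C\subset X$ of class $\beta$ which meets each $E_i$ transversally in $m_i$ distinct points.\\[1ex]
Suppose that $m_3\geq 1$. We add $3d-1-\sum_im_i$ general points of multiplicity one. The new class is still standard, so Lemma \ref{decomposition} and Proposition \ref{chainnodal} apply to it. The resulting curve meets each new exceptional curve transversally in one point. Blowing these down does not change its singularities, and we obtain $C$.\\[1ex]
The case $m_3=0$ is classical. Take $m_1$ general lines through $p_1$, $m_2$ general lines through $p_2$, and $d-m_1-m_2$ further general lines. The union of their strict transforms is nodal and transversal to the $E_i$, and it is connected because $m_1<d$. By Section \ref{smoothing}, we can smooth the nodes belonging to a spanning tree of its dual graph and keep the others. This gives $C$.\\[1ex]
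The curve $C$ has exactly $p_a(\beta)$ nodes, so $p_a(\beta)\geq 0$. Since $K\cdot\beta<0$, we can smooth any $g$ of them by Section \ref{smoothing}. The result is an irreducible nodal curve of genus $g$ which still meets each $E_i$ transversally in $m_i$ distinct points. Its image in the plane has an ordinary $m_i$-fold point at $p_i$, and Theorem \ref{nodal} is proved.\\[1ex]
Corollary \ref{homogeneous} follows. The inequality $3d>rm$ is necessary by Section \ref{gw}. For $r\geq 9$ it implies $d>3m$, so that the class is standard and Theorem \ref{nodal} applies.

\subsection{Classification of the classes of rational curves}

We prove Theorem \ref{rational}, starting with the usual Cremona reduction. Suppose that $\beta$ is the class of an irreducible curve, of any genus, with $K\cdot\beta<0$. If $d=0$, the curve is one of the $E_i$. Otherwise $d>0$ and all $m_i\geq 0$. We order the $m_i$, and if $\beta$ is not standard, a quadratic transformation lowers $d$. Repeating this, we arrive at $E_r$ or at a standard class. If $m_1=d$ in the latter, the curve is a line through $p_1$, and its class is $H-E_1$. Hence $\beta$ satisfies (4).\\[1ex]
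By Section \ref{gw}, an irreducible rational curve has $K\cdot\beta<0$. Thus (1) implies (4). By Theorem \ref{nodal} and Section \ref{blowups}, condition (4) implies $p_a(\beta)\geq 0$ and $V(\beta,g)\neq\emptyset$ for $0\leq g\leq p_a(\beta)$. This gives (2), and together with the reduction above it gives the last assertion of the theorem.\\[1ex]
If (2) holds, then $K\cdot\beta<0$, and $V(\beta,0)$ has dimension $n_\beta$ by Section \ref{smoothing}. So one of its members passes through $n_\beta$ general points, and (3) follows from Section \ref{gw}. The same section shows that (3) implies (1).\\[1ex]
It remains to compare (4) and (5). For a standard class with $m_1<d$ and $\sum_im_i<3d$, we have
\begin{align*}
\sum_im_i^2&\leq m_1(m_1+m_2-2m_3)+m_3\sum_im_i\\
&\leq m_1(d-3m_3)+m_3\sum_im_i<d(d-3m_3)+3dm_3=d^2.
\end{align*}
The last inequality is strict because the non-negative numbers $d-3m_3$ and $m_3$ are not both zero. Thus $\beta^2>0$, and $\beta$ is nef since it is the class of an irreducible curve. The classes $E_r$ and $H-E_1$ give the other two cases of (5), so (4) implies (5).\\[1ex]
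Conversely, the class of a $(-1)$-curve satisfies (1). A non-zero nef class has $d>0$ and all $m_i\geq 0$, so the reduction above takes it to a standard class. If $m_1=d$ there, this class is $d(H-E_1)$. It has square zero and anticanonical degree $2d$, so (5) forces $d=1$. Hence (5) implies (4), and Theorem \ref{rational} is proved.

\subsection{Additional simple points}

To prove Corollary \ref{simple}, let $s$ be the number of indices with $m_i=1$. Let $X'$ be the blow-up at the other points, and let $\beta'$ be the image of $\beta$ in ${\rm Pic}(X')$. Then $p_a(\beta')=p_a(\beta)$. By Theorem \ref{nodal} and Section \ref{smoothing}, the variety $V(\beta',g)$ is non-empty precisely for $0\leq g\leq p_a(\beta)$, and then has pure dimension
$$n=-K\cdot\beta+s+g-1.$$
Blowing down identifies $V(\beta,g)$ with the set of curves in $V(\beta',g)$ which contain the $s$ general points as smooth points. An $n$-dimensional family of irreducible curves has such a member if and only if $s\leq n$. This inequality reads $g\geq 1+K\cdot\beta$, as claimed.

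\section{Combinatorics of chains}\label{comb}

So far we have used one chain in each class. We finish by recording what the set of all chains says about the number of curves, and what a single chain says about the position of the nodes.

\subsection{A lower bound for Gromov-Witten invariants}

\begin{pro}
If $-K\cdot\beta=1$, then $N_\beta$ is at least the number of chains of class $\beta$. In particular, if $d=3k$ and $\sum_im_i=9k-1$, then $N_\beta$ is at least the number of $k\times r$-matrices with entries in $\{0,1\}$, row sums $8,9,\ldots,9$ and column sums $m_1,\ldots,m_r$.
\end{pro}

A chain $S$ can be recovered from the stable map $f_S$: the sheet $D_1$ is the only one on which $z=0$ is a smooth point of $T_S$, and this determines the order of the sheets. By Lemma \ref{rigid} and Section \ref{unramified}, different chains of class $\beta$ therefore deform to different stable maps to the blow-up at nearby general points. Each of these contributes at least one to $N_\beta$ by Section \ref{gw}. A matrix as in the statement defines a chain of class $\beta$, in which $S_j$ consists of those $E_i$ for which the entry in position $(j,i)$ is zero. This proves the proposition.

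\subsection{The nodes of a deformed chain}

Let $S$ be a chain as in Proposition \ref{chainnodal}, and let $n_\Gamma$ be the number of indices $j$ with $\Gamma\in S_j$. Section \ref{conclusion} locates the nodes of $C_t$. One lies near $o$, where the free ends of $D_1$ and $D_k$ cross, and $k-1$ lie over $U_0$. There is one over $U_\Gamma$ for each pair $j<l$ with $\Gamma\in S_l\setminus S_j$. The remaining ones are crossings of leaves. The total is
$$k+\sum_{j<l}|S_l\setminus S_j|+\sum_{\{\Gamma,\Gamma'\}}n_\Gamma n_{\Gamma'}\,(\Gamma\cdot\Gamma'),$$
where the last sum ranges over the pairs of different curves in $\cE$. Using
$$\sum_{j<l}|S_l\setminus S_j|=(r-9)\binom{k}{2}-\sum_\Gamma\binom{n_\Gamma}{2},\qquad\sum_\Gamma n_\Gamma=k(r-9)+1,$$
one finds that this total equals $(\beta(S)^2+1)/2=p_a(\beta(S))$, in agreement with the adjunction formula.\\[1ex]
For example, for curves of degree $17$ with ten points of multiplicity five, Lemma \ref{decomposition} produces the chain
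$$\{E_3,L_{34}\},\quad\{E_3\},\quad\{E_4\},\quad\{E_4\},\quad\{L_{34}\}.$$
The three terms above are $5$, $7$ and $8$, and they account for the $120-100=20$ nodes of the resulting rational curve.

\end{document}
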